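\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}
\newtheorem*{clai}{Claim}
\newtheoremstyle{maintheorem}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1 \thmnote{#3}.}
\theoremstyle{maintheorem}
\newtheorem*{mainthm}{Theorem}

\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\QQ}{\mathbb{Q}}
\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\U}{\mathcal{U}}
\newcommand*{\Lt}{(\!(\tau)\!)}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
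\DeclareMathOperator{\supp}{supp}
\newcommand*{\hrk}{\widehat{\rk}}
\let\leq\leqslant
\let\geq\geqslant
\let\phi\varphi

\begin{document}

\title[Agrarian rigidity and L\"uck approximation]{Agrarian rigidity and L\"uck approximation in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely generated, residually finite, non-amenable groups which satisfy L\"uck approximation over every field, along every residual chain and every sofic approximation. Any finitely generated residually torsion-free nilpotent group is a retract of such a group.

The construction rests on a rigidity theorem for Sylvester rank functions. Using the same theorem, we determine all rank functions on the group algebra of Thompson's group $F$ over an arbitrary field. We also show that $F$ and the non-amenable Lodha--Moore group have exactly one epic agrarian embedding each, so that for these groups agrarian Betti numbers and $L^2$-Betti numbers agree whichever embedding is used.
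\end{abstract}

\maketitle

\section{Introduction}

In 1974, Lewin~\cite{Lewin} found that the group algebra of a free group can have non-isomorphic skew fields of fractions. This affects the agrarian invariants of Henneke--Kielak~\cite{HK}, which are computed from a chosen embedding of $\ZZ G$ in a skew field. For a finitely generated agrarian group $G$, they showed that the agrarian Betti numbers are independent of the choice precisely when $\ZZ G$ has only one skew field of fractions. This holds for amenable $G$ because of the Ore condition~\cite{Tamari}. The same argument applies to no other group, since the Ore condition forces amenability~\cite[Appendix]{Bartholdi}.

A second problem of uniqueness arises in approximation. Let $X$ be a free $G$-CW-complex of finite type, and let $(G_i)$ be a \emph{residual chain}, that is, a descending chain of normal subgroups of finite index with trivial intersection. L\"uck~\cite{Luck} proved that for $K=\QQ$ the numbers
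\[
b_n(G_i\backslash X;K)\big/|G:G_i|
\]
converge to the $L^2$-Betti numbers of $X$. The approximation conjecture in positive characteristic asks for convergence over every field $K$, to a limit independent of the chain, and likewise for sofic approximations; see~\cite{JaikinSurvey}. It is known for amenable groups~\cite{Elek,LLS}. For other groups there are results about particular towers, such as $p$-adic analytic ones~\cite{BLLS}, and about the infimum over all finite covers~\cite{AOS}. To our knowledge, the conjecture had not been established for any non-amenable sofic group.

Both problems ask whether certain \emph{Sylvester rank functions} on $KG$ coincide. We give a criterion for this which does not need $G$ to be amenable.

\subsubsection*{Rigidity}
A group of homeomorphisms of an open interval is \emph{micro-supported} if every open subinterval contains the support of a non-trivial element. Piecewise projective examples include Thompson's group $F$, the finitely presented non-amenable group of Lodha--Moore~\cite{LM}, and Monod's group $H(\RR)$~\cite{Monod}.

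\begin{mainthm}[\ref{theo:line}]
Let $G$ be a micro-supported group of increasing piecewise projective homeomorphisms of an open interval, and let $K$ be a field. Then $KG$ has at most one skew field of fractions. If $K\subseteq\CC$ then it has exactly one, and the resulting Betti numbers are the $L^2$-Betti numbers.
\end{mainthm}

For $F$ we describe all rank functions. Since $F$ is biorderable, $KF$ embeds in a skew field of Malcev--Neumann series; let $\rk_{MN}$ denote the rank over this skew field.

\begin{mainthm}[\ref{theo:thompson}]
Let $K$ be a field. The Sylvester matrix rank functions on $KF$ are exactly the functions $\theta\rk_0+(1-\theta)\rk_{MN}$, where $\theta\in[0,1]$ and $\rk_0$ is a rank function pulled back from $K[F/F']=K\ZZ^2$.
\end{mainthm}

This is a counterpart, valid in all characteristics, of the classification of characters of $F$ by Dudko--Medynets~\cite{DM}.

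\subsubsection*{Application}
Our main application concerns approximation.

\begin{mainthm}[\ref{theo:approx}]
Every finitely generated residually torsion-free nilpotent group is a retract of a finitely generated residually torsion-free nilpotent group $G$ such that the following hold for every field $K$.
\begin{enumerate}
\item The algebra $KG$ has exactly one skew field of fractions $D$.
\item Along every sofic approximation of $G$, the normalised ranks of any matrix over $KG$ converge to its rank over $D$.
\item For every free $G$-CW-complex $X$ of finite type, every residual chain $(G_i)$ and every $n$, we have
\[
\lim_{i\to\infty}\frac{b_n(G_i\backslash X;K)}{|G:G_i|}=b_n^D(X).
\]
\end{enumerate}
\end{mainthm}

The group $G$ is residually finite. The retract may be any finitely generated free or right-angled Artin group, so $G$ need not be amenable.

\smallskip
The proofs have two ingredients. In Section~\ref{sec:visible}, commuting conjugates of a single group element give a Vandermonde matrix, which makes copies of a matrix over $KG$ nearly equivalent to a large Toeplitz matrix. This forces a rank function to behave like a natural extension in the sense of Jaikin-Zapirain~\cite{JaikinBase}. Mghirbi--Douglas~\cite[Section~2]{MD} use conjugation and distinct eigenvalues for a related purpose, namely to force one particular matrix to be invertible over a skew field.

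The second ingredient, in Section~\ref{sec:unique}, is an induction on the complexity of rational expressions. This method is due to Hughes~\cite{Hughes} and Dicks--Herbera--S\'anchez~\cite{DHS}. It was developed further by Gr\"ater~\cite{Grater} and, for rank functions, by Jaikin-Zapirain--L\'opez-\'Alvarez~\cite{JL}. We prove the version we need in full.

\smallskip
Our results concern uniqueness. We do not settle the existence problems, namely whether all torsion-free or all left-orderable groups are agrarian. Nor do we obtain a finitely presented group in Theorem~\ref{theo:approx}.

\section{Rank functions}

Throughout, $K$ is a field, and rings and their homomorphisms are unital. A \emph{skew field of fractions} of a ring $R$ is a skew field which contains $R$ and is generated by it. We count these up to isomorphism over $R$. Thus the epic agrarian embeddings of $G$ are the skew fields of fractions of $\QQ G$. Given a skew field $D\supseteq KG$, we write $b_n^D(X)=\dim_D H_n(D\otimes_{\ZZ G}C_*(X))$.

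\begin{defi}
A \emph{(Sylvester matrix) rank function} on a ring $R$ assigns a non-negative real number to every matrix over $R$ in such a way that $\rk(0)=0$, $\rk(1)=1$, and
\begin{gather*}
\rk(AB)\leq\min\{\rk A,\rk B\},\\
\rk\begin{pmatrix}A&C\\0&B\end{pmatrix}\geq\rk\begin{pmatrix}A&0\\0&B\end{pmatrix}=\rk A+\rk B.
\end{gather*}
A rank function on $KG$ is \emph{fixed-point free} if $\rk(1-g)=1$ for all $g\in G\smallsetminus\{1\}$.
\end{defi}

A skew field has only one rank function. By Cohn~\cite[Theorem~4.3.5]{Cohn}, two skew fields of fractions of $R$ inducing the same rank function on $R$ are isomorphic.

\subsection{Lengths}
We will want to speak of kernels and images. The following construction, which is well known (compare~\cite{CB}), allows us to do so for an arbitrary rank function.

\begin{lemm}\label{lemm:model}
Let $\rk$ be a rank function on $R$. There is an abelian category with a non-negative real function $\ell$ on its objects, additive on short exact sequences and vanishing only on zero objects, together with an object $V$ and a homomorphism $R\to\End(V)$, such that
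\[
\rk A=\ell\big(\im(A\colon V^n\to V^m)\big)
\]
for every $m\times n$ matrix $A$ over $R$.
\end{lemm}
\begin{proof}
By~\cite{Malcolmson}, the formula $\dim(R^n/R^mA)=n-\rk A$ defines an isomorphism invariant of finitely presented left modules. It is additive on direct sums, and $\dim M_2\leq\dim M_1+\dim M_3$ whenever $M_1\to M_2\to M_3\to0$ is exact.

The finitely presented additive functors from finitely presented left modules to abelian groups form an abelian category, in which the representable functors are projective~\cite{Auslander}. Every object $Y$ has a resolution
\[
0\to\Hom(M_3,-)\to\Hom(M_2,-)\to\Hom(M_1,-)\to Y\to0
\]
with $M_1\to M_2\to M_3\to0$ exact. Set $\ell(Y)=\dim M_1-\dim M_2+\dim M_3\geq0$. This is well defined by the lemmas of Schanuel and Yoneda, and additive by the horseshoe lemma.

Let $V$ be the forgetful functor. The kernel of $A$ on $V^n$ is $\Hom(R^n/R^mA,-)$, which gives the formula for $\rk A$. Finally, pass to the quotient by the Serre subcategory of objects of length zero.
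\end{proof}

We call $V$ a \emph{model} of $\rk$, and write $\U=\End(V)$. The formula of Lemma~\ref{lemm:model} defines a rank function on $\U$. Over $\U$, matrices of rank zero vanish and square matrices of full rank are invertible. Conversely, any non-zero object with an action of $R$ defines a rank function, once we divide $\ell$ by the length of the object.

\subsection{Stability}
Fix a non-principal ultrafilter $\mathfrak u$ on the natural numbers and a central variable $\tau$. For a matrix $B=\sum_nB_n\tau^n$ over the ring of Laurent series $\U\Lt$, put
\[
B_{[m]}=(B_{i-j})_{1\leq i,j\leq m}\qquad\text{and}\qquad\hrk B=\lim_{m\to\mathfrak u}\frac{\rk B_{[m]}}m.
\]
On matrices over $\U[\![\tau]\!]$ the map $B\mapsto B_{[m]}$ is multiplicative, so $\hrk$ is a rank function there. The matrices $(\tau B)_{[m]}$ and $B_{[m]}$ agree after one block row is deleted from each. Hence $\hrk(\tau B)=\hrk B$, and so $\hrk$ is a rank function on all of $\U\Lt$.

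\begin{defi}
Let $H\leq G$ and let $\phi\colon H\to\ZZ$ be a homomorphism. Given a rank function $\rk$ on $KG$, define $\iota\colon KH\to\U\Lt$ by $\sum\lambda_gg\mapsto\sum\lambda_gg\tau^{\phi(g)}$. We say that $\rk$ is \emph{$\phi$-stable} if $\hrk\,\iota(A)=\rk A$ for all matrices $A$ over $KH$.
\end{defi}

\section{A uniqueness criterion}\label{sec:unique}

\subsection{Rational expressions}
We define terms and expressions by simultaneous recursion. A \emph{term} is a formal product
\[
t=\lambda\,p_1^{-1}\cdots p_k^{-1}\,g,
\]
where $\lambda\in K^\times$, $g\in G$, $k\geq0$, and the $p_i$ are expressions, called the \emph{denominators} of $t$. An \emph{expression} is a finite, possibly empty, formal sum of terms. Its \emph{letters} are the group elements occurring in it at any depth. We conjugate an expression by conjugating its letters. We multiply expressions distributively, using conjugation to move group elements to the right.

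An expression is \emph{admissible} in a ring receiving the group algebra if every denominator, at any depth, evaluates to a unit. We use the same symbol for an admissible expression and its value.

The \emph{weight} is an ordinal below $\varepsilon_0$. For a term as above it is
\[
w(t)=\omega^{\alpha},\qquad\alpha=\omega^{w(p_1)}\oplus\dots\oplus\omega^{w(p_k)},
\]
where $\oplus$ is the natural (Hessenberg) sum. The weight of an expression is the natural sum of the weights of its terms. So the weight of a product is the natural product of the weights, and
\[
w(p)<w(p^{-1})=\omega^{\omega^{w(p)}}.
\]
We use the following standard facts. Natural sums, and natural products of non-zero ordinals, are strictly increasing in each argument. The ordinals below $\omega^\alpha$ are closed under natural sums. The ordinals below $\omega^{\omega^\beta}$ are closed under natural sums and products.

\begin{lemm}\label{lemm:cramer}
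Let $\rk$ be $\phi$-stable, where $\phi\colon H\to\ZZ$. Suppose that an expression $p$ with letters in $H$ is admissible in $\U$, and also in $\U\Lt$ via $\iota$, where its value is $\iota(p)$. Then $\rk p=\hrk\,\iota(p)$.
\end{lemm}
\begin{proof}
There are an $n\times n$ matrix $A$, a row $b$ and a column $c$ over $KH$ such that, in both rings, $A$ is invertible and $p$ has value $bA^{-1}c$. Indeed, sums and products of such representations are given by block diagonal and block triangular matrices. If $bA^{-1}c$ is a unit, then $A'=\left(\begin{smallmatrix}A&c\\b&0\end{smallmatrix}\right)$ is invertible, and the last diagonal entry of its inverse is $-(bA^{-1}c)^{-1}$.

In both rings the value of $p$ has rank equal to the rank of $A'$ minus $n$. Now apply stability to $A'$.
\end{proof}

\subsection{The induction}

\begin{theo}\label{theo:unique}
Let $G$ be a group, and suppose that a non-zero homomorphism $\phi_H\colon H\to\ZZ$ has been chosen for every non-trivial finitely generated $H\leq G$. Then at most one rank function on $KG$ is $\phi_H$-stable for all $H$. If such a function exists, it is induced by an embedding of $KG$ in a skew field.
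\end{theo}
\begin{proof}
Let $\rk_1$ and $\rk_2$ be two such functions, possibly equal. Let $\U_1$ and $\U_2$ be the endomorphism rings of their models, and map $KG$ diagonally to $S=\U_1\times\U_2$. We prove by induction on $w(p)$ that the value of an expression $p$ admissible in $S$ is zero or a unit. We may assume that $p$ is not empty.

Call an expression \emph{normalised} if all its denominators are normalised and one of its terms ends in the letter $1$. The value of $p$ equals that of $p'g$, where $g\in G$ and $p'$ is normalised, admissible and of the same weight. To see this, rewrite the denominators in this form recursively, move the resulting group elements to the right, and factor out the last letter of one term. So we assume that $p$ is normalised.

Let $H$ be generated by the letters of $p$. If $H$ is trivial, the value of $p$ lies in $K$ and we are done. Otherwise put $\phi=\phi_H$. Consider expressions with letters in $H$. A term is \emph{homogeneous} if its denominators are homogeneous, say of degrees $d_1,\dots,d_k$; its degree is then $\phi(g)-\sum d_i$. An expression is homogeneous of degree $d$ if all its terms are. By recursion, a normalised homogeneous expression has degree $0$ and all its letters lie in $\ker\phi$. As $\phi\neq0$, the expression $p$ is not homogeneous.

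\begin{clai}
Let $q$ be admissible in $S$, with letters in $H$ and with $w(q)\leq w(p)$. Then $q$ is admissible in $S\Lt$, and $\iota(q)=\sum q_n\tau^n$ for expressions $q_n$ admissible in $S$. If $q$ is homogeneous of degree $d$, we may take $q_d=q$ and all other $q_n$ empty. If $q$ is not homogeneous, we may arrange that $w(q_n)<w(q)$ for all $n$.
\end{clai}

We prove the claim by recursion on the structure of $q$. The homogeneous case is immediate.

Let $r$ be a denominator of a term of $q$. If $r$ is homogeneous of degree $d$, then $\iota(r)^{-1}=r^{-1}\tau^{-d}$. Suppose that $r$ is not homogeneous. Since $r$ is a unit of $S$, Lemma~\ref{lemm:cramer} shows that $\iota(r)\neq0$. Let $r_d$ be its first coefficient with non-zero value. We have $w(r_d)<w(r)<w(p)$, so $r_d$ is a unit by the main induction. Therefore $\iota(r)$ is invertible. The coefficients of its inverse are finite sums of products of $\pm r_d^{-1}$ and the $r_n$. All these factors have weight below $w(r^{-1})=\omega^{\omega^{w(r)}}$, and hence so do the coefficients. In particular, we have shown that $q$ is admissible in $S\Lt$.

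Next, let $t=\lambda p_1^{-1}\cdots p_k^{-1}g$ be a term of $q$ which is not homogeneous. Each coefficient of $\iota(t)$ is a finite sum of products $\lambda c_1\cdots c_kg$, where $w(c_i)\leq w(p_i^{-1})$ for all $i$, with at least one inequality strict. Each product has weight below $w(t)$. So does their sum, because $w(t)$ is a power of $\omega$.

Finally, suppose that $q$ is not homogeneous. Then it has a term which is not homogeneous, or two homogeneous terms of different degrees. For every $n$, each term contributes at most its own weight to $q_n$, and in either case some term contributes strictly less. This proves the claim.

\smallskip
By the claim and the inductive hypothesis, every coefficient of $\iota(p)$ is zero or a unit. Thus $\iota(p)$ is zero or a unit in $S\Lt$. By Lemma~\ref{lemm:cramer}, the numbers $\rk_1p$ and $\rk_2p$ are both $0$ or both $1$. Hence $p$ is zero or a unit in $S$, which completes the induction.

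It follows that the values of admissible expressions form a skew field $D\subseteq S$. Through the two projections, $\rk_1$ and $\rk_2$ both restrict to the unique rank function on $D$. So they agree on $KG$.

It remains to see that every non-zero $a\in KG$ has non-zero image in $D$. We argue by induction on $|\supp a|$, and may assume that $\supp a$ contains $1$ and generates a non-trivial subgroup $H$. For $\phi=\phi_H$, the coefficients of $\iota(a)$ come from elements of $KH$ with smaller support, not all zero. Those which are non-zero map to units. Therefore $\iota(a)$ is a unit, and $\rk_1a=1$.
\end{proof}

\section{Visible quotients}\label{sec:visible}

We now give a group-theoretic condition which implies stability.

\begin{defi}
Let $H\leq G$. An epimorphism $\pi\colon H\to Q$ is \emph{visible in $G$} if the following holds. For every finite $E\subseteq\ker\pi$ and every finite $T\subseteq H$ on which $\pi$ is injective, there is an element $y\in G$ centralising $E$ whose conjugates $t^{-1}yt$, for $t\in T$, are pairwise distinct and commute with each other.
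\end{defi}

\begin{prop}\label{prop:vandermonde}
Let $\pi\colon H\to Q$ be visible in $G$, with $Q$ amenable. Then every fixed-point free rank function on $KG$ is $(\psi\circ\pi)$-stable for every homomorphism $\psi\colon Q\to\ZZ$.
\end{prop}
\begin{proof}
Adding zero rows or columns, it is enough to consider an $n\times n$ matrix $A=\sum_{g\in\Sigma}A_gg$. Here $\Sigma\subseteq H$ is finite and contains $1$, and the $A_g$ are matrices over $K$. Fix a set-theoretic section $s$ of $\pi$. For $q,q'\in Q$ define a matrix over $K[\ker\pi]$ by
\[
A_{q,q'}=\sum_{g\in\Sigma,\ q\pi(g)=q'}A_g\,s(q)\,g\,s(q')^{-1}.
\]
Then $s(q)A=\sum_{q'}A_{q,q'}s(q')$. For finite $X,Y\subseteq Q$, write $A_{X,Y}=(A_{q,q'})_{q\in X,q'\in Y}$ and $X^+=X\pi(\Sigma)\supseteq X$.

Fix $X$. By visibility there is $y\in G$ commuting with the entries of $A_{X,X^+}$, such that the elements $y_q=s(q)^{-1}ys(q)$, for $q\in X^+$, are distinct and commute. For $Y\subseteq X^+$ consider the block matrix
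\[
M_{Y,N}=\big(y^ks(q)I_n\big)_{q\in Y,\,0\leq k<N}=\big(s(q)y_q^kI_n\big)_{q\in Y,\,0\leq k<N}.
\]
Since $\rk$ is fixed-point free, the differences $y_q-y_{q'}$ with $q\neq q'$ are units in $\U$. The Vandermonde determinant shows that $M_{Y,|Y|}$ is invertible over $\U$. Moreover, $y^ks(q)A=\sum_{q'}A_{q,q'}y^ks(q')$ for $q\in X$, that is,
\[
M_{X,N}\,A^{\oplus N}=A_{X,X^+}\,M_{X^+,N}.
\]
Taking $N=|X|$ and $N=|X^+|$ gives $|X|\rk A\leq\rk A_{X,X^+}\leq|X^+|\rk A$. Consequently, for every finite $X\subseteq Q$,
\begin{equation}\label{eq:box}
\big|\rk A_{X,X}-|X|\rk A\big|\leq n\,|X^+\smallsetminus X|.
\end{equation}

Now let $\phi=\psi\circ\pi$ and $B=\iota(A)_{[m]}$. We regard $B$ as an $nm\times nm$ matrix over $KH$ supported in $\Sigma$, so that~\eqref{eq:box} gives
\begin{equation}\label{eq:boxB}
\big|\rk B_{X,X}-|X|\rk B\big|\leq nm\,|X^+\smallsetminus X|.
\end{equation}
The $n\times n$ blocks of $B_{X,X}$ are indexed by pairs $(q,i)$ and $(q',j)$, and vanish unless $\psi(q)+i=\psi(q')+j$. After reordering rows and columns,
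\[
B_{X,X}=\bigoplus_{k\in\ZZ}A_{X_k,X_k},\qquad X_k=\{q\in X\mid k-m\leq\psi(q)\leq k-1\}.
\]
Each $q\in X$ lies in exactly $m$ of the sets $X_k$. If $q\pi(g)$ also lies in $X$, then it belongs to all but at most $|\phi(g)|$ of these. With $C=\sum_{g\in\Sigma}|\phi(g)|$, we get
\[
\sum_k|X_k^+\smallsetminus X_k|\leq m\,|\Sigma|\,|X^+\smallsetminus X|+C|X|.
\]
Sum~\eqref{eq:box} over the sets $X_k$, compare the result with~\eqref{eq:boxB}, and divide by $|X|$. As $X$ runs through F{\o}lner sets of $Q$, we obtain
\[
\big|\rk\iota(A)_{[m]}-m\rk A\big|\leq nC.
\]
Dividing by $m$ and passing to the limit finishes the proof.
\end{proof}

Let us call a subgroup $H\leq G$ \emph{visibly indicable} if it has an epimorphism, visible in $G$, onto an amenable group which maps onto $\ZZ$.

\begin{theo}\label{theo:rigid}
Suppose that every non-trivial finitely generated subgroup of $G$ is visibly indicable. Then $KG$ has at most one fixed-point free rank function, and such a function is induced by an embedding in a skew field. In particular, $KG$ has at most one skew field of fractions. If $K\subseteq\CC$ then it has exactly one, and this skew field induces the von Neumann rank.
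\end{theo}
\begin{proof}
The first assertion combines Proposition~\ref{prop:vandermonde} and Theorem~\ref{theo:unique}. The rank function of a skew field of fractions is fixed-point free, which gives the second. Finally, $G$ is torsion-free, so no $g\neq1$ fixes a non-zero vector of $\ell^2(G)$. Thus the von Neumann rank is fixed-point free.
\end{proof}

Groups satisfying this hypothesis are locally indicable, so existence for $K\subseteq\CC$ was already known from~\cite{JL}. The new content is uniqueness. The hypothesis can always be achieved by enlarging the group.

\begin{coro}
Every locally indicable group is a retract of a locally indicable group with exactly one epic agrarian embedding.
\end{coro}
\begin{proof}
Starting from the given group $G_0$, put $G_{n+1}=\big(\bigoplus\ZZ[G_n/\ker\phi]\big)\rtimes G_n$. The sum runs over all epimorphisms $\phi$ from finitely generated subgroups of $G_n$ onto $\ZZ$. Each such $\phi$ is visible in $G_{n+1}$: take $y$ to be the basis element given by the trivial coset of $\ker\phi$. The union of the $G_n$ is locally indicable, retracts onto $G_0$, and satisfies the hypothesis of Theorem~\ref{theo:rigid}.
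\end{proof}

\section{Groups acting on the line}

\subsection{Piecewise projective groups}
Piecewise projective maps are understood to have finitely many pieces.

\begin{theo}\label{theo:line}
Let $G$ be a micro-supported group of increasing piecewise projective homeomorphisms of an open interval, and let $K$ be a field. Then $KG$ has at most one skew field of fractions. If $K\subseteq\CC$ then it has exactly one, and the resulting Betti numbers are the $L^2$-Betti numbers.
\end{theo}
\begin{proof}
We verify the hypothesis of Theorem~\ref{theo:rigid}. Let $H\leq G$ be non-trivial and finitely generated, and let $u\geq-\infty$ be the infimum of the points moved by $H$. Immediately to the right of $u$, each $h\in H$ agrees with a M\"obius transformation $\pi(h)$ fixing $u$. By the choice of $u$, one of the finitely many generators of $H$ has non-trivial image under $\pi$. So $Q=\pi(H)$ is isomorphic to a non-trivial finitely generated subgroup of $\RR\rtimes\RR_{>0}$. It is therefore solvable and maps onto $\ZZ$.

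Let $E\subseteq\ker\pi$ and $T\subseteq H$ be finite, with $\pi$ injective on $T$. Choose an interval $(u,v)$ on which $E$ acts trivially and each $t^{-1}$, for $t\in T$, agrees with $\pi(t)^{-1}$. Distinct M\"obius transformations agree in at most two points. Hence there is an open interval $J\subseteq(u,v)$ whose images $t^{-1}J$ are pairwise disjoint. Any $y\in G\smallsetminus\{1\}$ supported in $J$ centralises $E$, and its conjugates $t^{-1}yt$ have disjoint non-empty supports. Thus $\pi$ is visible.
\end{proof}

\subsection{Thompson's group}
We view $F$ as a piecewise linear group acting on $(0,1)$. The proof above shows that Theorem~\ref{theo:rigid} applies to $F$, so $\rk_{MN}$ is the only fixed-point free rank function on $KF$. To classify all rank functions, we need to understand fixed points.

We use the following facts from~\cite[Section~4]{CFP}. The commutator subgroup $F'$ is simple and non-abelian, and consists of the compactly supported elements. For a standard dyadic open interval $J$, the group $F_J$ of elements compactly supported in $J$ is isomorphic to $F'$. Every finite subset of $F'$ can be conjugated into $F_J$.

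Let $V$ be any object with an action of $KF$ in a category as in Lemma~\ref{lemm:model}. For a finite set $S\subseteq F$ write $V^S=\bigcap_{g\in S}\ker(1-g)$, and put
\[
\theta(V)=\inf\{\ell(V^S)\mid S\subseteq F'\text{ finite}\}.
\]
The infimum is unchanged if $S$ is required to lie in a given $F_J$.

\begin{lemm}\label{lemm:fixed}
For every $x\in F\smallsetminus\{1\}$ we have $\ell(V^x)\leq\theta(V)$.
\end{lemm}
\begin{proof}
Write $\theta=\theta(V)$, and fix $m\geq1$ and $\varepsilon>0$. Choose a standard dyadic interval $J$ whose images $x^jJ$, for $j\in\ZZ$, are pairwise disjoint. Inside $J$ choose disjoint standard dyadic intervals $J_1,\dots,J_m$, and pick non-trivial $y_k\in F_{J_k}$.

The elements $y_k^{-1}z^{-1}y_kz$ with $z\in F_{J_k}$ generate a non-trivial normal subgroup of $F_{J_k}$, and hence all of it. So there is a finite set $E_k\subseteq F_{J_k}$ such that
\[
\ell(V^{S_k})\leq\theta+\varepsilon,\qquad\text{where }S_k=\{y_k^{-1}z^{-1}y_kz\mid z\in E_k\}.
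\]
Put $E=\{1\}\cup E_1\cup\dots\cup E_m$.

Let $F$ act diagonally on $V^m$. Let $R\colon V^m\to V$ be the row $(y_1,\dots,y_m)$, and define
\[
Z_n=\bigcap_{j=0}^{n-1}\ker(x^jRx^{-j}).
\]
These subobjects decrease, so $\delta_n=\ell(Z_n)-\ell(Z_{n+1})$ tends to $0$. The subobject $xZ_n=\bigcap_{j=1}^n\ker(x^jRx^{-j})$ contains $Z_{n+1}$ with quotient of length $\delta_n$. It is invariant under $F_J$, because the entries of the rows defining it are supported away from $J$. Therefore
\[
Y=\bigcap_{z\in E}z^{-1}Z_{n+1}\qquad\text{satisfies}\qquad\ell(Y)\geq\ell(Z_n)-|E|\delta_n.
\]
For $z\in E_k$, the row $z^{-1}Rz-R$ vanishes on $Y$. Its $k$-th entry is $z^{-1}y_kz-y_k$, and its other entries are zero. Hence $Y\subseteq\bigoplus_kV^{S_k}$, and we conclude that $\lim_n\ell(Z_n)\leq m(\theta+\varepsilon)$.

On the other hand, $x$ acts trivially on $(V^x)^m\cap\ker R$, so this subobject lies in every $Z_n$. Its length is at least $m\,\ell(V^x)-\ell(V)$. Thus $\ell(V^x)\leq\theta+\varepsilon+\ell(V)/m$, for all $m$ and $\varepsilon$.
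\end{proof}

\begin{theo}\label{theo:thompson}
Let $K$ be a field. The Sylvester matrix rank functions on $KF$ are exactly the functions $\theta\rk_0+(1-\theta)\rk_{MN}$, where $\theta\in[0,1]$ and $\rk_0$ is a rank function pulled back from $K[F/F']=K\ZZ^2$.
\end{theo}
\begin{proof}
Convex combinations of rank functions are rank functions. Conversely, let $V$ be a model of a rank function on $KF$, and let $\theta=\theta(V)$. For finite $S\subseteq F'$ and non-trivial $x\in S$, Lemma~\ref{lemm:fixed} gives
\[
\theta\leq\ell(V^S)\leq\ell(V^x)\leq\theta.
\]
So $V_0=V^x$ has length $\theta$ and does not depend on $x\in F'\smallsetminus\{1\}$. In particular, $V_0$ is $F$-invariant, and $F'$ acts trivially on it.

Apply the same argument to $V/V_0$. It gives an $F$-invariant subobject $V_1\supseteq V_0$ such that $F'$ acts trivially on $V_1/V_0$ and $\ell(V_1/V_0)=\theta(V/V_0)$. For $g,h\in F'$ we have $(1-g)(1-h)=0$ on $V_1$, so $g$ and $h$ commute there. As $F'$ is perfect, it acts trivially on $V_1$. Thus $V_1=V_0$ and $\theta(V/V_0)=0$. By Lemma~\ref{lemm:fixed}, the endomorphism $1-x$ of $V/V_0$ is invertible for every $x\in F\smallsetminus\{1\}$.

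For $x\in F'\smallsetminus\{1\}$, the subobject $W_x=(1-x)V$ has length $1-\theta$ and maps onto $V/V_0$. Hence $V=V_0\oplus W_x$. If $x'\in F'\smallsetminus\{1\}$ commutes with $x$, then $(1-x)(1-x')V$ lies in $W_x\cap W_{x'}$ and still maps onto $V/V_0$, so $W_x=W_{x'}$. Any two elements of $F'$ commute with a common non-trivial element of $F'$. Therefore $W=W_x$ is independent of $x$, and so it is $F$-invariant.

We have found an $F$-invariant decomposition $V=V_0\oplus W$. The action on $V_0$ factors through $F/F'$. If $W\neq0$, its rank function is fixed-point free and therefore equals $\rk_{MN}$.
\end{proof}

In particular, a homomorphism from $KF$ to a skew field either factors through $K\ZZ^2$ or is injective, and in the second case its image generates the Malcev--Neumann skew field of fractions.

\section{Application to L\"uck approximation}

\subsection{Sofic rank functions}
A \emph{sofic approximation} of a countable group $G$ is a sequence of maps $\sigma_i\colon G\to\Sym(X_i)$, with $X_i$ finite, satisfying two conditions. For all $g,h\in G$, the proportion of points $x$ with $\sigma_i(g)\sigma_i(h)x=\sigma_i(gh)x$ tends to $1$. For all $g\neq1$, the proportion of points fixed by $\sigma_i(g)$ tends to $0$. The actions on the quotients of a residual chain are an example.

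Extending $\sigma_i$ linearly, we get a rank function
\[
\rk_\sigma A=\lim_{i\to\mathfrak u}\frac{\operatorname{rank}_K\sigma_i(A)}{|X_i|}
\]
on $KG$. Let us call a rank function on $KG$ \emph{tame} if it gives rank $1$ to every non-zero element whose support generates an amenable subgroup. Tame rank functions are fixed-point free, and embeddings in skew fields induce tame rank functions. The next lemma is a form of the known amenable case of approximation.

\begin{lemm}\label{lemm:tame}
If $KG$ has no zero divisors, then $\rk_\sigma$ is tame.
\end{lemm}
\begin{proof}
Let $a=\sum a_gg\neq0$ be supported in an amenable subgroup $H$, and let $\varepsilon>0$. Choose a finite non-empty $\Phi\subseteq H$ such that $\supp(ah)\subseteq\Phi$ for at least $(1-\varepsilon)|\Phi|$ elements $h\in\Phi$. The corresponding elements $ah$ are linearly independent.

Let $W$ be the space of functions $f\colon X_i\to K$ with $\sum a_gf(\sigma_i(g)x)=0$ for all $x$. Then $\dim W=|X_i|-\operatorname{rank}_K\sigma_i(a)$. Choose $P\subseteq X_i$ such that restriction $W\to K^P$ is an isomorphism.

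For all but $o(|X_i|)$ points $x$, the map $h\mapsto\sigma_i(h)x$ is injective on $\Phi$ and pulls every $f\in W$ back to a function annihilating the elements $ah$ above. For such $x$, the restrictions of $W$ to $\sigma_i(\Phi)x$ form a space of dimension at most $\varepsilon|\Phi|$. Hence $|P\cap\sigma_i(\Phi)x|\leq\varepsilon|\Phi|$. Counting the pairs $(h,x)\in\Phi\times X_i$ with $\sigma_i(h)x\in P$, we obtain $|P|\leq(\varepsilon+o(1))|X_i|$.
\end{proof}

\begin{prop}\label{prop:tame}
Let $G$ be locally indicable, and suppose that every non-amenable finitely generated subgroup of $G$ is visibly indicable. Then $KG$ has at most one tame rank function.
\end{prop}
\begin{proof}
We apply Theorem~\ref{theo:unique}. If $H$ is not amenable, choose $\phi_H$ to factor through a visible amenable quotient. Tame rank functions are then $\phi_H$-stable by Proposition~\ref{prop:vandermonde}.

If $H$ is amenable, choose any $\phi_H\neq0$. The algebra $KH$ has no zero divisors, so it is an Ore domain~\cite{Tamari}. For a tame rank function, the non-zero elements of $KH$ become units in $\U$. Hence its restriction to $KH$ is the rank over the Ore skew field of fractions.

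The wreath product $\ZZ\wr H$ is also amenable and locally indicable. The Ore rank of its group algebra is fixed-point free and restricts to the Ore rank of $KH$. The identity map of $H$ is visible in $\ZZ\wr H$, with $y$ a generator of one copy of $\ZZ$. By Proposition~\ref{prop:vandermonde}, the Ore rank of $KH$ is $\phi_H$-stable.
\end{proof}

\subsection{Residually finite examples}

\begin{theo}\label{theo:approx}
Every finitely generated residually torsion-free nilpotent group is a retract of a finitely generated residually torsion-free nilpotent group $G$ such that the following hold for every field $K$.
\begin{enumerate}
\item The algebra $KG$ has exactly one skew field of fractions $D$.
\item Along every sofic approximation of $G$, the normalised ranks of any matrix over $KG$ converge to its rank over $D$.
\item For every free $G$-CW-complex $X$ of finite type, every residual chain $(G_i)$ and every $n$, we have
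\[
\lim_{i\to\infty}\frac{b_n(G_i\backslash X;K)}{|G:G_i|}=b_n^D(X).
\]
\end{enumerate}
\end{theo}
\begin{proof}
Let $\Lambda$ be the given group. Finitely generated torsion-free nilpotent groups embed in groups of unitriangular integer matrices~\cite[Chapter~5]{Segal}. So there are unitriangular representations $\rho_k\colon\Lambda\to\operatorname{GL}_{d_k}(\ZZ)$, for $k\geq1$, whose kernels intersect trivially. Let $\Lambda$ act on $W_k=M_{d_k}(\ZZ)$ by left multiplication through $\rho_k$. We will make all the $\rho_k$ visible by adding three generators.

Let $U_k$ be free abelian with basis $e_0,\dots,e_{k+1}$. Define endomorphisms $\alpha$ and $\beta$ of $U_k$ by
\[
\alpha e_i=e_{i+1}\quad(0\leq i<k),\qquad\beta e_k=e_{k+1},
\]
with all other basis vectors sent to $0$. Put $M=\prod_kW_k\otimes U_k$. The group $\Lambda$ acts on the first tensor factors. The automorphisms $1+\alpha$ and $1+\beta$ act on the second factors, and generate a group $B$. This group is metabelian, since for each $k$ it fixes $e_{k+1}$ and acts on $U_k/\ZZ e_{k+1}$ through a cyclic group. Define
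\[
v=(I\otimes e_0)_k\in M,\qquad G=\langle v,\Lambda\times B\rangle\leq M\rtimes(\Lambda\times B).
\]
Then $G$ is finitely generated, and the projection $r\colon G\to\Lambda$ is a retraction with solvable kernel.

The group $G$ acts on each $W_k\otimes U_k$ by affine maps whose linear parts are simultaneously unitriangular, so the image of each action is torsion-free nilpotent. These actions are jointly faithful, because a tensor product of two unipotent matrices is the identity only if both factors are. Hence $G$ is residually torsion-free nilpotent. In particular, it is residually finite, biorderable and locally indicable.

The subgroup $G\cap M$ is invariant under $\alpha$ and $\beta$, so it contains $y_k=\beta\alpha^kv$. In $U_j$ we have $\beta\alpha^ke_0=0$ unless $j=k$. Thus $y_k$ has $k$-th coordinate $I\otimes e_{k+1}$, and all its other coordinates vanish. It is centralised by $M$ and by $B$, and so for every $g\in G$ we have
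\[
g^{-1}y_kg=\rho_k(r(g))^{-1}\otimes e_{k+1}\in M.
\]
It follows that the restriction of $\rho_k\circ r$ to any subgroup of $G$, viewed as a map onto its image, is visible.

Let $H\leq G$ be finitely generated and non-amenable. Then $r(H)\neq1$, so $\rho_k(r(H))\neq1$ for some $k$. This group is finitely generated, torsion-free and nilpotent, so it is amenable and maps onto $\ZZ$. Thus $H$ is visibly indicable. By Proposition~\ref{prop:tame}, the algebra $KG$ has at most one tame rank function.

Since $G$ is biorderable, the Malcev--Neumann construction provides a skew field of fractions $D$ of $KG$. Every skew field of fractions induces a tame rank function, which proves~(1). By Lemma~\ref{lemm:tame}, the function $\rk_\sigma$ is the rank over $D$ for every sofic approximation $\sigma$ and every non-principal ultrafilter. This proves~(2). Finally, (3) follows by applying~(2) to the boundary matrices of $X$ and the actions of $G$ on the quotients $G/G_i$.
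\end{proof}

\end{document}
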